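# Stability is dense: approximation and h-principles for stable Hamiltonian structures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every closed coorientable hypersurface in a symplectic manifold is a limit of nondegenerate stable hypersurfaces in the $C^{1,\vartheta}$ topology, for every $\vartheta<1$. By an example of Cieliebak, Frauenfelder and Paternain, this is false in $C^2$. A version for families shows that, in every dimension, contact forms in the same almost contact class are homotopic through stable Hamiltonian structures. In dimension three we classify stable Hamiltonian structures up to homotopy: the only invariants are the cohomology class and the homotopy class of the Reeb vector field.

## 1. Introduction

Let $M$ be a closed connected oriented manifold of dimension $2n+1\ge3$. A *Hamiltonian structure* on $M$ is a closed 2-form $\omega$ of maximal rank. A *framing* is a 1-form $\alpha$ with $\alpha\wedge\omega^n>0$. It determines the *Reeb field* $R$ by $\iota_R\omega=0$ and $\alpha(R)=1$. A framing $\lambda$ is *stabilizing* if $\ker\omega\subset\ker d\lambda$, and $(\omega,\lambda)$ is then a *stable Hamiltonian structure* (SHS). The stabilizing forms of a given $\omega$ form a convex set.

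A hypersurface in a symplectic manifold is *stable* if its induced Hamiltonian structure has a stabilizing form. A structure is *nondegenerate* if no linearized return map of a closed Reeb orbit has a root of unity as an eigenvalue. A *stable homotopy* is a smooth path of SHS along which $[\omega]$ is constant. A *formal homotopy* is a path of 2-forms of maximal rank, not necessarily closed.

Stability and nondegeneracy are the standard hypotheses for compactness in symplectic field theory (SFT) [BEHWZ]. This raises two basic questions. Can they be achieved by a small perturbation? And what does a stable homotopy preserve?

### Previous results

On the first question, the general results have been negative.

- Cieliebak, Frauenfelder and Paternain [CFP] showed that stability is not open, and found a $C^2$-open set of unstable hypersurfaces in a 6-manifold. They suggested that it may be impossible to achieve nondegeneracy while keeping stability.
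- Cardona [C] proved non-openness in symplectic 4-manifolds. He records as unknown whether stable hypersurfaces can be approximated by nondegenerate stable ones.
- Cardona and Gironella [CG] showed that stable hypersurfaces are not $C^3$-dense in any isotopy class when the ambient dimension is at least eight.
- There are pairs $(\omega,\lambda)$ that are not $C^2$-limits of nondegenerate SHS [CV1, CG]. In dimension three, a structure that is already stable can be approximated by Morse–Bott ones [CV1].

On the second question, Cieliebak and Volkov proved that in dimension three the stable homotopy classes form a discrete set [CV1], and that each is supported by an open book [CV2]. Existence in a given formal class and cohomology class was known in dimension three [CV1]. For rational cohomology classes it follows in all dimensions from [BEM] and [CV1].

The h-principle for homotopies was expected to fail. From a conditional invariance statement for SFT, [CV1] deduces that the standard contact form on $S^3$ is not stably homotopic to an overtwisted one.

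### New results

**Theorem A (approximation).** *Let $\omega$ be any Hamiltonian structure on $M$ and $\alpha$ any framing. There are smooth functions $h_k$ and 1-forms $\lambda_k$ such that $(\omega+d(h_k\alpha),\lambda_k)$ is a nondegenerate SHS for all large $k$, and*
$$\|h_k\|_{C^m}\le C_m\,k^{m/2-1}\log k\quad(m\ge0),\qquad \|\lambda_k-\alpha\|_{C^0}\to0. \tag{1}$$
*Consequently, every closed coorientable hypersurface in a symplectic manifold of dimension at least four is a limit of smooth nondegenerate stable hypersurfaces in $C^{1,\vartheta}$, for every $\vartheta<1$.*

The last sentence follows from the first part. A neighbourhood of the hypersurface is $(M\times(-\epsilon,\epsilon),\,\omega+d(r\alpha))$, and the graph of $h$ carries the form $\omega+d(h\alpha)$. By interpolation, (1) gives $\|h_k\|_{C^{1,\vartheta}}\le Ck^{(\vartheta-1)/2}\log k$.

Thus one can stretch the neck along a $C^1$-small perturbation of any closed cooriented hypersurface. By [CFP], $C^{1,\vartheta}$ cannot be replaced by $C^2$. The two classical sources of stability, contact type and global cross-sections, do not give a $C^1$-dense set even together; see the introduction of [CEP].

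**Theorem B (families).** *Let $(\omega_\tau,\alpha_\tau)$, $\tau\in[0,1]$, be a smooth path of framed Hamiltonian structures. For large $k$ there are smooth paths $h_{k,\tau}$ and $\lambda_{k,\tau}$, satisfying (1) uniformly in $\tau$, such that each $(\omega_\tau+d(h_{k,\tau}\alpha_\tau),\lambda_{k,\tau})$ is an SHS.*

**Theorem C (h-principles in all dimensions).**

1. *Every 2-form of maximal rank on $M$ is formally homotopic to a nondegenerate SHS in any prescribed class of $H^2(M;\mathbb R)$.*
2. *Let $(\omega_\tau,\alpha_\tau)$, $\tau=0,1$, be SHS with $d\alpha_\tau=c_\tau\omega_\tau$ for constants $c_\tau$. This includes contact forms and symplectic mapping tori. They are stably homotopic if and only if $\omega_0$ and $\omega_1$ are cohomologous and formally homotopic.*
3. *Two closed hypersurfaces of contact type that are smoothly isotopic in a symplectic manifold are isotopic through stable hypersurfaces.*

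**Theorem D (classification in dimension three).** *Let $\dim M=3$ and $\mathfrak a\in H^2(M;\mathbb R)$. Taking the Reeb field gives a bijection from the stable homotopy classes of SHS with $[\omega]=\mathfrak a$ to the homotopy classes of nowhere vanishing vector fields on $M$.*

Every almost contact class contains an overtwisted contact structure [BEM]. Hence the standard contact form on $S^{2n+1}$ is stably homotopic to an overtwisted one, and every exact SHS in dimension three is stably homotopic to a positive contact form.

These statements reverse the conditional conclusions of [CV1]. They agree with the unconditional result there, that the map from contact classes to stable homotopy classes on $S^3$ is not bijective. They also show that contact homology has no extension to SHS that is invariant under all stable homotopies. Our proofs use no holomorphic curves.

We do not classify arbitrary SHS in dimensions above three. Nor do we decide whether a stable hypersurface is a $C^\infty$-limit of nondegenerate stable ones.

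### Method

Take a line bundle with curvature close to $k\omega$. Twist its connection by $n+2$ different large multiples of $\alpha$, and choose an approximately holomorphic section for each twist. The phase difference of two such sections defines a closed 1-form which, after normalization, is close to $\alpha$ away from their zeros. We then perturb $\omega$ so that, near the zeros, all the relevant closed forms take the same value on the Reeb field. They can then be patched into a stabilizing form.

The peak sections are Donaldson's [D]; their odd-dimensional theory is developed in [IMP, MT]. Using a twisted connection to make a phase rotate along a flow comes from the Giroux–Mohsen construction of open books [G]. Section 4 is in the spirit of the regularization of normal crossings divisors in [TMZ]. We need a nonstandard scaling, so we prove the required transversality directly, using the Lovász local lemma.

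## 2. Rescaling

We treat Theorems A and B together. The parameter $\tau$ ranges over $P=\{0\}$ or $P=[0,1]$, and we often omit it. Put $\xi=\ker\alpha$. Choose an $\omega$-compatible complex structure $J$ on $\xi$, smoothly in $\tau$, and set $JR=0$. Define
$$\ell=\log k,\qquad K=\sqrt{k\ell},\qquad g_k=k\,\omega(\cdot,J\cdot)+\ell^2\alpha^2 .$$
Lengths refer to $g_k$ unless stated otherwise. Constants never depend on $k$, $\tau$ or the point of $M$. The meaning of "$k$ large" may depend on all constants already chosen.

At each $p\in M$ choose coordinates in $\mathbb C^n\times\mathbb R$, centred at $p$, such that:

- $\omega$ is the standard form $\omega_{\rm st}$ of $\mathbb C^n$, and $R$ is the last coordinate field;
- at the origin, $\xi=\mathbb C^n$ and $J=i$.

To obtain them, take Darboux coordinates on a transversal tangent to $\xi_p$ and flow by $R$. By compactness these charts have uniform size and uniform bounds on all derivatives.

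Multiply the $\mathbb C^n$-coordinates by $\sqrt k$ and the last coordinate by $\ell$. We call the resulting coordinates $(x,t)$ a *$k$-chart*. On its ball of radius $10\log\ell$ the following hold uniformly, with all derivatives.

- We have $k\omega=\omega_{\rm st}$, and $(\ell\alpha,\xi,J,g_k)$ converges to $(dt,\mathbb C^n,i,g_{\rm eucl})$.
- A fixed smooth 2-form has coefficients $O(1/(\ell\sqrt k))$. In particular,
$$K\,d\alpha=O(\ell^{-1/2}),\qquad \ell\,d\alpha=O(k^{-1/2}). \tag{2}$$

Transition maps between $k$-charts have bounded derivatives of every order, because the new $x$-coordinates do not depend on $t$. This remains true for charts at parameters with $|\tau-\tau'|=O(1/k)$. In that case the $t$-derivatives of the new $x$-coordinates are $O(1/k)$ before rescaling, and rescaling multiplies them by at most $\sqrt k$. The data $\xi,J,g_k$ at two such parameters differ by $o(1)$ in $k$-charts.

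A family of tensors depending on $k$ and $\tau$ is *bounded* if, for each $m$, its $C^m$ norms on the unit balls of all $k$-charts are bounded by a constant. For sections of line bundles we use covariant derivatives. No bounds on $\tau$-derivatives are required.

With respect to a fixed metric on $M$, a bounded function has $C^m$ norm $O(k^{m/2})$, and a bounded 1-form has $C^0$ norm $O(\sqrt k)$.

## 3. Transverse sections

Let $\tau_j=j/k$ run over the points of $P\cap k^{-1}\mathbb Z$. For each $j$ choose a closed 2-form $F_j$ such that $k\omega_{\tau_j}+F_j$ has periods in $2\pi\mathbb Z$. We can take all $F_j$ in one bounded subset of a finite-dimensional space of closed forms. Let $(L_j,\nabla)$ be a Hermitian line bundle with curvature $-i(k\omega_{\tau_j}+F_j)$.

A *label* is a pair $A=(j,a)$ with $0\le a\le n+1$. The $n+2$ labels with the same $j$ form a *system*. Put
$$w_a=e^a,\qquad \nabla^A=\nabla-iKw_a\,\alpha_{\tau_j}\quad\text{on }L_j .$$
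A section $s_A$ of $L_j$ is always differentiated with $\nabla^A$.

The system $j$ and its labels are *$d$-active* at $\tau$ if $|\tau-\tau_j|<(d+1)/k$. *Active* means $(n+1)$-active. When $P=\{0\}$ there is just one system, and activity can be ignored.

For a set $Z$ of labels write
$$s_Z=(s_A)_{A\in Z},\qquad |s_Z|=\max_{A\in Z}|s_A|,\qquad N_Z=s_Z^{-1}(0).$$
Let $\partial s$ and $\bar\partial s$ be the complex linear and antilinear parts of $\nabla s|_\xi$.

**Lemma 1.** *There are $\eta>0$ and, for large $k$, sections $s_A$ independent of $\tau$, with the following properties at each $\tau$. The active sections are bounded, and satisfy $|\bar\partial s_A|=o(1)$ uniformly. If $Z$ consists of active labels and $1\le|Z|\le n+1$, then*
$$|s_Z(q)|+\big|v\circ\nabla s_Z(q)|_\xi\big|\ge\eta \tag{3}$$
*for all $q\in M$ and all unit complex covectors $v$ on the fibre containing $s_Z(q)$.*

*Suppose also that we are given sets $\Gamma_\tau\subset M$ for $\tau=0,1$, depending on $k$. Assume that the intersection of $\Gamma_\tau$ with each unit ball can be covered by $C/r$ balls of radius $r$, for all $r\in(0,1)$. Then we can arrange in addition that $|s_A|\ge\eta$ on $\Gamma_\tau$ for every $A$ active at $\tau$.*

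*Proof.* **Peak sections.** Fix $A=(j,a)$ and work in a $k$-chart centred at $p$, at the parameter $\tau_j$. By (2), the curvature of $\nabla^A$ is $-i\omega_{\rm st}+O(\ell^{-1/2})$. In the radial gauge, therefore,
$$\nabla^A=d+\tfrac14\sum_m(x_m\,d\bar x_m-\bar x_m\,dx_m)+o(1)$$
on the ball of radius $10\log\ell$, with all derivatives.

For the limiting connection, $\exp(-(|x|^2+t^2)/4)$ is holomorphic in $x$. Cut it off between the radii $\log\ell$ and $2\log\ell$ to obtain a section $\sigma_{p,0}$. Put $\sigma_{p,m}=x_m\sigma_{p,0}$ for $1\le m\le n$. At distance $r$ from $p$,
$$|\nabla^{b}\sigma_{p,m}|\le C_b\,e^{-r^2/5}\quad(b\ge0),\qquad |\bar\partial\sigma_{p,m}|\le o(1)\,e^{-r^2/5}.$$

Let $\Lambda_j$ be a maximal 1-separated subset of $M$, and set
$$s_A=\sum_{p\in\Lambda_j}\sum_{m=0}^n c_{A,p,m}\,\sigma_{p,m}.$$
Here the vectors $c_{A,p}$ are independent and uniformly distributed in the unit ball of $\mathbb C^{n+1}$.

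A ball of radius $r\in[1,5\log\ell]$ contains at most $Cr^{2n+1}$ points of $\Lambda_j$. Thus $s_A$ is bounded and $\bar\partial s_A=o(1)$, uniformly over all choices of coefficients. The same holds for every partial sum.

If $q$ is within distance 1 of $p$, the affine map $c_{A,p}\mapsto(s_A(q),\partial s_A(q))\in\mathbb C^{n+1}$ has uniformly invertible linear part, as one sees in the limiting model. So this 1-jet has a bounded probability density.

**Bad events.** Fix a large constant $D$ and put $\eta=D^{-2n-2}$. Consider a triple $(j,p,Z)$ where $p\in\Lambda_j$, $1\le|Z|\le n+1$, and all systems $j'$ meeting $Z$ satisfy $|j'-j|\le2n+4$. Truncate the sums defining $s_Z$ to the centres within distance $D$ of $p$. The *bad event* of the triple is that, for these truncated sections at the parameter $\tau_j$, the left side of (3) is less than $2\eta$ for some $v$ and some $q$ in the closed unit ball about $p$.

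We claim that it has probability at most $C\eta$, with $C$ independent of $D$. Let $m=|Z|$. The pairs $(q,v)$, with $v$ taken up to phase, have an $\eta$-net with at most $C\eta^{-(2n+1)-2(m-1)}$ elements. If the event occurs, the left side of (3) is at most $C\eta$ at some element of the net.

Fix such an element, and a label $A\in Z$ with $|v_A|\ge m^{-1/2}$. The other $m-1$ sections all have modulus at most $C\eta$ at $q$ with probability at most $C\eta^{2(m-1)}$. Given those sections, $(s_A(q),\partial s_A(q))$ must lie in a specified ball of radius $C\eta$. This has probability at most $C\eta^{2n+2}$. Multiplying the three bounds proves the claim.

For the last assertion of the lemma, add the events that a truncated active section has modulus less than $2\eta$ somewhere on the part of $\Gamma_\tau$ in the unit ball about $p$. Each has probability at most $C\eta^{-1}\eta^2=C\eta$.

**Avoiding all bad events.** For large $k$, each event shares random variables with at most $\Delta=CD^{2n+1}$ others. The Lovász local lemma [AS, Ch. 5] says that all the events can be avoided if each has probability at most $1/(e(\Delta+1))$. This holds for large $D$, since $\eta\Delta\le C/D$.

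Removing the truncation changes the sections by at most $Ce^{-D^2/10}$ in $C^1$ on the unit ball. For large $D$ this changes the left side of (3) by less than $\eta/2$. Replacing $\tau_j$ by $\tau$ with $|\tau-\tau_j|\le1/k$ changes it by $o(1)$. ∎

Fix these sections. For active $Z$, inequality (3) has two consequences.

- **(T1)** If $|Z|=n+1$, then $|s_Z|>\eta/2$ everywhere. Indeed, $\xi$ has complex rank $n$, so some $v$ annihilates the image of $\partial s_Z$.
- **(T2)** If $|Z|\le n$, then $\nabla s_Z|_\xi$ has a right inverse of norm at most $4/\eta$ wherever $|s_Z|\le\eta/2$. In particular $N_Z$ is a submanifold of codimension $2|Z|$.

## 4. Making the zero sets invariant

### Split maps

Let $\Theta$ be a closed 2-form that is nondegenerate on $\xi$. Let $R_\Theta$ span its kernel, with $\alpha(R_\Theta)=1$. For a function $f$, define $X_f\in\xi$ by $\iota_{X_f}\Theta=-df$ on $\xi$, and put $\{f,g\}=\Theta(X_f,X_g)$. For first integrals of $R_\Theta$, this is the usual Poisson bracket on a local transversal.

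A locally defined map $z$ to $\mathbb C^d$ is *split* at a point if two conditions hold there:

- $dz(R_\Theta)=0$;
- the real components of $z$ have the same brackets as the coordinates of $(\mathbb C^d,\omega_{\rm st})$.

This is a closed condition on the point. It is preserved by composing $z$ with a Poisson map.

### Normal coordinates

Let $Z$ be a set of at most $n$ labels. In each system that meets $Z$, let $b<c$ be the two smallest indices whose labels are not in $Z$. We call $s_b,s_c$ the *frame sections* of $Z$ in that system, and we drop $j$ from the notation.

Write $\theta_a=\arg s_a$ in a local unitary trivialization of $L_j$. For each label $(j,a)\in Z$ define
$$\mu_a=\frac{w_a-w_c}{w_b-w_c},\qquad z_a=s_a\exp\big(-i(\mu_a\theta_b+(1-\mu_a)\theta_c)\big).$$
These functions form a map $z^Z$ to $\mathbb C^{|Z|}$, defined locally wherever the frame sections do not vanish. It is independent of the trivialization. A change of the branches of the arguments multiplies its components by constant phases, which affects none of the constructions below.

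Put $\beta_b=\operatorname{Im}(\nabla s_b/s_b)$. Since $w_a=\mu_aw_b+(1-\mu_a)w_c$, the terms containing $K\alpha_{\tau_j}$ cancel in the identity
$$dz_a=e^{-i(\mu_a\theta_b+(1-\mu_a)\theta_c)}\Big(\nabla s_a-is_a\big(\mu_a\beta_b+(1-\mu_a)\beta_c\big)\Big). \tag{4}$$
So $z^Z$ is bounded wherever the frame sections are bounded away from zero. Along $N_Z$, its derivative equals $\nabla s_Z$ up to phases.

**Lemma 2.** *Let $A\notin Z$ and $|Z|<n$. If $z^{Z\cup\{A\}}$ is split at a point where no section of the systems involved vanishes, then $z^Z$ is split there.*

*Proof.* Write $z'=z^{Z\cup\{A\}}$. If $s_A$ is not a frame section of $Z$, then $z^Z$ is a coordinate projection of $z'$.

Suppose $s_A=s_b$. The new frame in this system consists of $s_c$ and one further section. The argument of $z'_a$ is $\theta_a$ minus an affine function of $w_a$, and this affine function equals $\theta_c$ at $w_c$. Affine functions of the weights cancel in $\theta_a-\mu_a\theta_b-(1-\mu_a)\theta_c$. Hence
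$$z_a=z'_a\exp(-i\mu_a\arg z'_b),$$
and the components in other systems are unchanged. This is a Poisson map, because $\arg z'_b$ commutes with every other complex coordinate and its conjugate. The case $s_A=s_c$ is the same, with $1-\mu_a$ in place of $\mu_a$. ∎

### The perturbation

Let $U_Z(\delta)$ be the open set where $|s_Z|<\delta$ and the frame sections of $Z$ do not vanish. Call $\Theta$ *$(C,\varepsilon)$-compatible* if, for all $u,v\in\xi$,
$$\Theta(v,Jv)\ge C^{-1}|v|^2,\qquad|\Theta(u,v)|\le C|u||v|,\qquad|\Theta(Ju,Jv)-\Theta(u,v)|\le\varepsilon|u||v| .$$
These conditions are convex in $\Theta$. They imply that $\alpha$ frames $\Theta$. If $\Theta$ is also bounded, then $\ell^{-1}R_\Theta$ is bounded.

**Proposition 3.** *For each $d\in\{1,\dots,n+1\}$ there is a constant $C_d$ with the following property. For every $\varepsilon>0$ there are $\delta\in(0,\eta/2]$ and, for large $k$, bounded 1-forms $\gamma$ depending smoothly on $\tau$, such that $\Theta=k\omega+d\gamma$ is $(C_d,\varepsilon)$-compatible and satisfies:*

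**(S$_d$)** *The map $z^Z$ is split on $U_Z(\delta)$ whenever $Z$ is $d$-active and $d\le|Z|\le n$.*

*Moreover, $\gamma$ vanishes wherever all active sections have modulus at least $\eta/2$.*

*Proof.* We use descending induction on $d$. For $d=n+1$ take $\gamma=0$.

Let $d\le n$ and $\varepsilon>0$. Apply the statement for $d+1$ with a number $\varepsilon'<\varepsilon/2$, to be specified in Step 3. This gives $\Theta$ and $\delta$.

Fix a $(d+1)$-active set $Z$ with $|Z|=d$, and write $z=z^Z$. By an *other section* we mean a $(d+1)$-active section whose label is not in $Z$. The frame sections are among these. We first observe:

$(*)$ *The map $z$ is split at every point of $U_Z(\delta)$ where some other section has modulus less than $\delta$.*

If $d=n$ there is no such point, by (T1). If $d<n$, then (S$_{d+1}$) and Lemma 2 give $(*)$ off the zero sets of the active sections. These zero sets are nowhere dense, so $(*)$ follows by continuity.

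**Step 1: a product form near $N_Z$.** Let $r_0<\delta/2$ be a small constant. Consider the region where $|z|<r_0$ and the frame sections have modulus greater than $\delta/8$. By (4) and (T2), $dz|_\xi$ is uniformly onto there. It is as close to complex linear as we wish if $r_0$ is small and $k$ is large. Thus $\Theta$ is uniformly nondegenerate on $\xi\cap\ker dz$.

Let $\mathcal H$ be the $\Theta$-orthogonal complement of $\xi\cap\ker dz$ in $\xi$. It is spanned by the fields $X_f$, where $f$ runs over the real components of $z$. The map $dz:\mathcal H\to\mathbb C^d$ has bounded inverse.

Let $T$ be the part of this region where the frame sections have modulus greater than $\delta/4$. For $q\in T$, lift the segment $u\mapsto uz(q)$, $0\le u\le1$, to a path $\pi_u(q)$ tangent to $\mathcal H$ with $\pi_1(q)=q$. The path has length $O(r_0)$. After decreasing $r_0$, it exists for all $u\in[0,1]$, and the modulus of each active section varies along it by less than $\delta/8$.

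The maps $\pi_u$ solve an ODE with bounded coefficients, so they have bounded derivatives. The map $(\pi_0,z)$ is a local diffeomorphism to $N_Z\times\mathbb C^d$; its inverse is given by lifting segments outwards. Near all these paths define
$$\Theta^\natural=\pi_0^*\Theta+z^*\omega_{\rm st}.$$
This is a product form, so $z$ is split for $\Theta^\natural$ wherever $\Theta^\natural$ is nondegenerate on $\xi$.

We have $\pi_0^*(\Theta^\natural-\Theta)=0$. The homotopy formula for $\pi_u$ therefore gives a bounded 1-form $\gamma_Z$ on $T$, smooth in $\tau$, with
$$d\gamma_Z=\Theta^\natural-\Theta,\qquad |\gamma_Z|=O(|z|).$$

**Step 2: $\gamma_Z=0$ wherever some other section has modulus less than $\delta/2$.** By $(*)$, the map $z$ is split for $\Theta$ near the whole path from such a point. There
$$\iota_{X_f}\Theta=-df=\iota_{X_f}z^*\omega_{\rm st}$$
on all of $TM$, for each real component $f$ of $z$. So the closed form $\Theta-z^*\omega_{\rm st}$ is annihilated by $\mathcal H$. It therefore equals its pullback by $\pi_0$, which is $\pi_0^*\Theta$. Hence $\Theta^\natural=\Theta$ along the path, and $\gamma_Z=0$ at the point.

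**Step 3: compatibility.** At a point of $N_Z\cap T$, the form $\Theta^\natural|_\xi$ is the direct sum of $\Theta|_{\xi\cap\ker dz}$ and $z^*\omega_{\rm st}|_{\mathcal H}$.

Suppose for a moment that $\Theta|_\xi$ is exactly $J$-invariant and $dz|_\xi$ is exactly complex linear. Then both subspaces are complex, and the sum is $(C',0)$-compatible. By (4), the constant $C'$ depends only on $C_{d+1}$, $\eta$ and the bound on $|\nabla s_A|$. In particular it does not depend on $\delta$ or $\varepsilon'$.

The linear data satisfying these bounds form a compact set. So we can choose $\varepsilon'$, depending only on these bounds and on $\varepsilon$, such that $\Theta^\natural$ is $(2C',\varepsilon/2)$-compatible along $N_Z\cap T$ for large $k$.

For a constant $r<r_0$, choose a cutoff function $\chi:[0,\infty)\to[0,1]$ that equals 1 near 0, is supported in $[0,r]$, and satisfies $|y\chi'(y)|\le r$. Such a function exists because $\int_0^r dy/y=\infty$. Then
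$$d\big(\chi(|z|)\gamma_Z\big)=\chi(|z|)(\Theta^\natural-\Theta)+O(r).$$
Every point of the support is within distance $O(r)$ of $N_Z\cap T$. The implied constants do not depend on $r$.

Put $C_d=4\max(C',C_{d+1})$. By convexity, if $r$ is small enough, then $\Theta+\kappa\,d(\chi(|z|)\gamma_Z)$ is $(C_d,\varepsilon)$-compatible for all $\kappa\in[0,1]$.

**Step 4: all sets $Z$ at once.** By Step 2, the form $\chi(|z^Z|)\gamma_Z$ is supported where $|z^Z|\le r<\delta/2$ and all other sections have modulus at least $\delta/2$. It therefore extends by zero to a bounded form on $M$. The supports belonging to different $(d+1)$-active sets of size $d$ are disjoint.

Choose smooth functions $\kappa_Z(\tau)\in[0,1]$ that equal 1 where $Z$ is $d$-active and are supported where $Z$ is $(d+1)$-active. Replace $\gamma$ by
$$\gamma+\sum_{|Z|=d}\kappa_Z(\tau)\,\chi(|z^Z|)\,\gamma_Z .$$
Boundedness, compatibility and the statement about the support of $\gamma$ follow from the above.

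To check (S$_d$), take $\delta'<\delta/2$ such that $\chi=1$ on $[0,\sqrt n\,\delta']$. Let $Y$ be $d$-active with $d\le|Y|\le n$. Each term with $Z\ne Y$ vanishes on $U_Y(\delta')$, since $Y$ contains a label outside $Z$.

If $|Y|>d$, the form is thus unchanged on $U_Y(\delta')$. If $|Y|=d$, the new form equals $\Theta^\natural$ on $U_Y(\delta')\cap T$. Near the remaining points of $U_Y(\delta')$, some frame section has modulus less than $\delta/2$, so the form is unchanged and $(*)$ applies. Hence (S$_d$) holds with $\delta'$. ∎

## 5. The stabilizing form

**Proposition 4.** *Let $\Theta=k\omega+d\gamma$ be $(C,\varepsilon)$-compatible, with $\gamma$ bounded, and suppose that (S$_1$) holds with $\delta\le\eta/2$. For large $k$, the form $\Theta$ has a stabilizing form $\lambda$, smooth in $\tau$, such that $K(\lambda-\alpha)$ is bounded.*

*Proof.* Fix a 1-active system $j$. Wherever $s_b$ and $s_c$ do not vanish, define the closed form
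$$\lambda_{bc}=\frac{d(\theta_b-\theta_c)}{K(w_b-w_c)}=\alpha_{\tau_j}+\frac{\beta_b-\beta_c}{K(w_b-w_c)}. \tag{5}$$

Choose a smooth $\rho:[0,\infty)\to[0,1]$ with $\rho=0$ on $[0,\delta/4]$ and $\rho=1$ on $[\delta/2,\infty)$. Put $\rho_a=\rho(|s_a|)$ and
$$\phi_{bc}=\rho_b\,\rho_c\prod_{a<c,\ a\ne b}(1-\rho_a),\qquad \lambda^j=\sum_{b<c}\phi_{bc}\,\lambda_{bc}.$$

Think of independent trials with success probabilities $\rho_0,\dots,\rho_{n+1}$. Then $\phi_{bc}$ is the probability that $b$ and $c$ are the first two successes. By (T1), at least two of the $\rho_a$ equal 1 at each point, so $\sum\phi_{bc}=1$. By (5), $K(\lambda^j-\alpha)$ is bounded. Hence
$$\lambda^j(R_\Theta)=1+O(\ell/K)>0 .$$

Now fix $q\in M$. Let $Z=\{a:|s_a(q)|<\delta\}$, within the system $j$, and let $b<c$ be the two smallest indices outside $Z$. Near $q$ we have $\rho_b=\rho_c=1$. So only the terms $\phi_{b'c'}$ with $c'\le c$ occur, and they involve only indices in $Z\cup\{b,c\}$. If $Z$ is empty, then $\lambda^j=\lambda_{01}$ is closed near $q$.

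Otherwise (S$_1$) gives $dz^Z(R_\Theta)=0$ near $q$. This has two consequences. First, the functions $\phi_{b'c'}$ are first integrals. Second, for $a\in Z$ and wherever $s_a\ne0$,
$$d\theta_a(R_\Theta)=\mu_a\,d\theta_b(R_\Theta)+(1-\mu_a)\,d\theta_c(R_\Theta).$$
So $d\theta_a(R_\Theta)$ is an affine function of $w_a$, and every form $\lambda_{b'c'}$ that occurs takes the value $\lambda_{bc}(R_\Theta)$ on $R_\Theta$. Therefore
$$\iota_{R_\Theta}d\lambda^j=\sum d\phi_{b'c'}(R_\Theta)\,\lambda_{b'c'}-\lambda_{bc}(R_\Theta)\sum d\phi_{b'c'}=0 .$$

Thus $\lambda^j$ stabilizes $\Theta$ whenever $j$ is 1-active. Combine the forms $\lambda^j$ by a partition of unity in $\tau$. ∎

### Proof of Theorem B

Take $\Theta$ and $\lambda$ from Propositions 3 and 4. It remains to put $\Theta/k$ in the form $\omega+d(h\alpha)$ by a diffeomorphism. We use Moser's argument.

On $M\times\mathbb R$, with last coordinate $y$, consider for $u\in[0,1]$ the closed forms
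$$\Xi_u=k\omega+u\,d\gamma+d(y\ell\alpha)=\Xi_u^0+y\ell\,d\alpha,\qquad \Xi^0_u=k\omega+u\,d\gamma+dy\wedge\ell\alpha .$$
By convexity of compatibility, $\Xi^0_u$ has bounded inverse. The field $X_u^0$ defined by $\iota_{X^0_u}\Xi^0_u=-\gamma$ is thus bounded, and it is independent of $y$.

Fix a constant $y_0>1+\sup|X_u^0|$. By (2), for large $k$ the form $\Xi_u$ is symplectic on $\{|y|\le y_0\}$. There the solution of $\iota_{X_u}\Xi_u=-\gamma$ satisfies $X_u=X_u^0+O(k^{-1/2})$, with all derivatives in $k$-charts.

Flow $M\times\{0\}$ along $X_u$ from $u=1$ back to $u=0$. This gives an embedding $(\varphi,H):M\to M\times\mathbb R$ with $H$ bounded and $(\varphi,H)^*\Xi_0=\Theta$.

In $k$-charts, $\varphi$ is $O(k^{-1/2})$-close, with derivatives, to the flow of the $M$-component of $X_u^0$. Hence $\varphi$ is a local diffeomorphism. It is homotopic to the identity, so it is a diffeomorphism. Both $\varphi$ and $\varphi^{-1}$ have bounded derivatives. Put
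$$h_k=\frac{\ell}{k}\,H\circ\varphi^{-1},\qquad\lambda_k=\varphi_*\lambda .$$
Then $\varphi^*(\omega+d(h_k\alpha))=\Theta/k$, so $(\omega+d(h_k\alpha),\lambda_k)$ is an SHS. Since $H\circ\varphi^{-1}$ is bounded, $h_k$ satisfies (1).

Evaluating $\iota_{X_u}\Xi_u=-\gamma$ on $\partial_y$ gives $\alpha(X_u)=0$. So $L_{X_u}\alpha=\iota_{X_u}d\alpha$, and (2) shows that $K(\varphi^*\alpha-\alpha)$ is bounded. Hence $K(\lambda_k-\alpha)$ is bounded. In a fixed metric this gives
$$\|\lambda_k-\alpha\|_{C^0}=O(\sqrt k/K)=O(\ell^{-1/2}).$$
All these constructions are smooth in $\tau$. ∎

## 6. Nondegeneracy: proof of Theorem A

Now $P=\{0\}$, so there is one system. Because $e$ is transcendental, every ratio $\mu_a=(w_a-w_c)/(w_b-w_c)$ with $a,b,c$ distinct is irrational.

**Lemma 5.** *Let $\Theta$ be bounded and compatible, and suppose that (S$_d$) holds with $\delta\le\eta/2$, where $d\ge1$. Let $k$ be large. Suppose that at a point $q$ the set $Y=\{a:|s_a(q)|<\delta\}$ has at least $d$ elements.*

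1. *The set $Y$, and the moduli $|s_a|$ for $a\in Y$, are constant along the orbit of $q$.*
2. *If the orbit is closed, it lies in $N_Y$. The map induced by its linearized return map on the normal bundle of $N_Y$ has no root of unity as an eigenvalue.*

*Proof.* Write $Y(q')$ for the corresponding set at $q'$. Consider the open set where $|s_Y|<\delta$. Each of its points $q'$ lies in $U_{Y(q')}(\delta)$, with $Y(q')\supset Y$. So the functions $|s_a|^2$, $a\in Y$, are first integrals on this open set. They are therefore constant along the whole orbit of $q$, and $Y(q')\supset Y$ along it. Exchanging $q$ and $q'$ gives equality. This proves (1).

The frame sections $s_b,s_c$ of $Y$ have modulus at least $\delta$ along the orbit. By (5), $\lambda_{bc}(R_\Theta)>0$ there. So if the orbit is closed, $\theta_b-\theta_c$ changes by $2\pi m$ over one period, with $m\ne0$.

Suppose $s_a\ne0$ on the orbit for some $a\in Y$. Since $z_a$ is locally constant along the orbit, $\theta_a-\theta_c$ changes by $2\pi m\mu_a$. But this change lies in $2\pi\mathbb Z$, which contradicts the irrationality of $\mu_a$. So the orbit lies in $N_Y$.

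The first integrals $z_a$ are normal coordinates for $N_Y$. Continuation around the orbit multiplies them by $e^{-2\pi im\mu_a}$. The normal eigenvalues are thus $e^{\pm2\pi im\mu_a}$, and none is a root of unity. ∎

We use the standard local form of the Hamiltonian Kupka–Smale theorem (see [R]).

**(KS)** *Let $(N,\omega',\alpha')$ be a closed framed Hamiltonian manifold and $O\subset N$ an open set. There are arbitrarily $C^\infty$-small functions $f$, vanishing to infinite order on $N\setminus O$, such that all closed orbits of $\omega'+d(f\alpha')$ that meet $O$ are nondegenerate.*

To recall the reason, take a simple closed orbit and a small flow box in $O$ that it crosses once. Variations of $f$ in this box act as time-dependent Hamiltonians. They produce all infinitesimal variations of the 1-jet of the symplectic return map. One then applies parametric transversality to the countably many conditions that a fixed point have a given root of unity as an eigenvalue.

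We rerun the induction of Proposition 3, dropping its last sentence and adding the following property.

**(N$_d$)** *Every closed orbit contained in some $N_Y$ with $|Y|\ge d$ is nondegenerate.*

We continue down to $d=0$, where $N_\emptyset=M$ and (S$_0$) means (S$_1$). Property (N$_{n+1}$) is vacuous by (T1).

Assume (S$_{d+1}$) and (N$_{d+1}$). For $|Z|=d$, the space $\xi\cap TN_Z$ is nearly complex, so $\Theta|_{N_Z}$ is a Hamiltonian structure framed by $\alpha$. Apply (KS) on $N_Z$ with
$$O_Z=\{q\in N_Z:\ |s_a(q)|>\delta/2\ \text{ for all }a\notin Z\}.$$
Extend the resulting function to a function $f_Z$ on $M$, supported where $|s_a|>\delta/3$ for all $a\notin Z$. Add $\sum_Zf_Z\alpha$ to $\gamma$.

For each $k$ we take the $f_Z$ so small that boundedness and compatibility are preserved, with an arbitrarily small loss in the constants. Each $f_Z$ vanishes near $N_{Z'}$ for the other sets $Z'$ of size $d$. It also vanishes on $U_Y(\delta/3)$ for $|Y|>d$. So (N$_{d+1}$) persists, and (S$_{d+1}$) holds with $\delta/3$.

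A closed orbit of the new form $\Theta|_{N_Z}$ is now of one of two kinds.

- It meets $O_Z$. Then it is nondegenerate within $N_Z$.
- It misses $O_Z$. Then it was already a closed orbit of $\Theta|_{N_Z}$ before the perturbation. By Lemma 5(1), the old field $R_\Theta$ is tangent to $N_Z$ along it, so it was a closed orbit of that field. By Lemma 5(2), it lies in some $N_Y$ with $|Y|>d$.

If $d=0$, this proves (N$_0$).

If $d\ge1$, now perform Steps 1–4 of Proposition 3 to obtain (S$_d$). These steps do not change $\Theta$ near the sets $N_Y$ with $|Y|>d$. They do not change $\Theta|_{N_Z}$ for $|Z|=d$ either, since the added 1-form vanishes on $N_Z$.

Orbits of the second kind are thus nondegenerate by (N$_{d+1}$). For an orbit of the first kind, apply Lemma 5 at one of its points in $O_Z$, where $Y=Z$. It shows that the orbit is also nondegenerate in the directions normal to the invariant manifold $N_Z$. This proves (N$_d$).

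At the end of the induction, $\Theta$ is nondegenerate and satisfies the hypotheses of Proposition 4. The argument of Section 5 now proves Theorem A. ∎

## 7. Proof of Theorem C

We use McDuff's h-principle [McD], also stated in [CV1, §2]. It says that the inclusion of the Hamiltonian structures in a fixed cohomology class into the 2-forms of maximal rank is a homotopy equivalence.

(1) McDuff's theorem gives a Hamiltonian structure in the required formal and cohomology classes. Apply Theorem A. The perturbation $d(h_k\alpha)$ is exact and $C^0$-small, so both classes are preserved.

(2) The conditions are clearly necessary. If they hold, McDuff's theorem gives a path $\omega_\tau$ of cohomologous Hamiltonian structures. Framings form a convex set, so $\alpha_0$ and $\alpha_1$ extend to a path of framings. Theorem B gives a stable homotopy $(\omega_\tau+d(h_\tau\alpha_\tau),\lambda_\tau)$ with $h_\tau$ small in $C^1$.

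For $\tau=0,1$, consider the path
$$\big(\omega_\tau+u\,d(h_\tau\alpha_\tau),\ (1+c_\tau uh_\tau)\,\alpha_\tau\big),\qquad 0\le u\le1 .$$
The 1-form is a framing, and its differential is $c_\tau$ times the 2-form. So this is a stable homotopy starting at $(\omega_\tau,\alpha_\tau)$. At $u=1$, interpolate linearly from its stabilizing form to $\lambda_\tau$. Concatenating these paths, with a smooth reparametrization, proves (2).

(3) Apply the construction in (2) to the forms induced along the isotopy, one component at a time. Choose a smooth family of collars with symplectic forms $\omega_\tau+d(r\alpha_\tau)$. Every 2-form in the resulting stable homotopy is induced on the graph of $uh_\tau$ in such a collar, for some $u\in[0,1]$. These graphs form the required isotopy. ∎

## 8. Dimension three: proof of Theorem D

An SHS is *supported* by an open book if $\omega$ is positive on the pages. Each binding component then has a sign, which records whether $\lambda$ is positive on its boundary orientation. We use two unconditional theorems of Cieliebak and Volkov.

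- Every SHS on a closed oriented 3-manifold is stably homotopic to one supported by an open book [CV2, Theorem 1.1].
- Two SHS supported by the same open book, with the same cohomology class and the same signs, are stably homotopic. This is proved in [CV1] and restated as (2′) in [CV2, §1].

Call an SHS $(\omega,\alpha)$ *tubular* if $d\alpha$ is supported in the interior of finitely many disjoint solid tori $S^1\times D^2$, in which the Reeb orbits are the circles $S^1\times\{\mathrm{pt}\}$.

**Lemma 6.** *Every SHS in dimension three is stably homotopic to a tubular one.*

*Proof.* By the two quoted theorems, it suffices to construct a tubular SHS supported by a given open book, with given class $\mathfrak a$ and given signs.

Let $\theta$ be the fibration of the open book. Near each binding component use coordinates $(\psi,r,\theta)$, where $\psi$ gives the boundary orientation. The pages are then oriented by $d\psi\wedge dr$.

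The Thurston–Winkelnkemper construction [TW] gives a 1-form $\varpi$ such that $d\varpi$ is positive on the pages and $\varpi=(1-r^2)\,d\psi$ near the binding. Choose a closed form $\sigma$ in the class $\mathfrak a$ that vanishes near the binding. Choose $g(r)$ supported near the binding, with $g=\pm r^2$ for small $r$ according to the prescribed sign.

For large $C$, the closed form
$$\omega=C\,d(\varpi+g\,d\theta)+\sigma$$
is positive on the pages. On a small tube $\{r\le r_1\}$ it equals $2Cr\,dr\wedge(\pm d\theta-d\psi)$. There its kernel is spanned by $\pm\partial_\psi+\partial_\theta$. In the coordinates $(\psi,re^{i(\theta\mp\psi)})$, the orbits of this field are the circles $S^1\times\{\mathrm{pt}\}$.

Let $\alpha=d\theta$ outside these tubes. Inside them put
$$\alpha=\rho(r)\,d\theta\pm(1-\rho(r))\,d\psi,$$
where $\rho=0$ near $0$ and $\rho=1$ near $r_1$. Then $\alpha$ takes the value 1 on $\pm\partial_\psi+\partial_\theta$, and $d\alpha=\rho'\,dr\wedge(d\theta\mp d\psi)$ annihilates this field. So $(\omega,\alpha)$ is a tubular SHS with the required class and signs. ∎

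*Proof of Theorem D.* A volume form identifies 2-forms of maximal rank with nowhere vanishing vector fields. So surjectivity follows from Theorem C(1); it was also proved in [CV1].

For injectivity, take two SHS in the class $\mathfrak a$ with homotopic Reeb fields. By Lemma 6 we may assume that both are tubular. By McDuff's theorem, they are the ends of a path $(\omega_\tau,\alpha_\tau)$ of framed Hamiltonian structures in the class $\mathfrak a$.

For $\tau=0,1$, let $\Gamma_\tau$ be the union, over the solid tori, of the links
$$S^1\times(k^{-1/2}\mathbb Z^2\cap D^2).$$
A unit $g_k$-ball projects to a set of diameter $O(k^{-1/2})$ in $D^2$. So its intersection with $\Gamma_\tau$ lies in a bounded number of orbit segments of bounded $g_k$-length. We may therefore use the last assertion of Lemma 1.

Propositions 3 and 4 now give a stable homotopy $(\Theta_\tau/k,\lambda_\tau)$ in the class $\mathfrak a$. It remains to join its ends to the given structures. Fix $\tau\in\{0,1\}$ and omit it from the notation.

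All active sections are bounded and have modulus at least $\eta$ on $\Gamma$. By the last sentence of Proposition 3, $\gamma$ vanishes on a neighbourhood of $\Gamma$ of fixed $g_k$-radius. So there is a constant $c_0\in(0,1)$ such that $\gamma$ vanishes over the discs of radius $c_0k^{-1/2}$ about the lattice points. We call these the *small discs*.

We move the support of $d\alpha$ into the small discs. On each solid torus, $d\alpha$ is the pullback of a 2-form $F$ compactly supported in the interior of $D^2$. Rescale a $\mathbb Z^2$-periodic partition of unity by $k^{-1/2}$, and use it to write $F=\sum_m F_m$. Here $F_m$ is supported in the open square of side $2k^{-1/2}$ centred at the lattice point $m$. Let $B_m$ be a multiple of a rescaled fixed bump form, supported in the small disc about $m$, with the same integral as $F_m$.

After dilating by $\sqrt k$, the form $F_m-B_m$ has size $O(1/k)$ with all derivatives, on a square of fixed size. The compactly supported Poincaré lemma gives a primitive of size $O(1/k)$. In the original coordinates this primitive has size $O(k^{-1/2})$.

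The squares have bounded overlap. Summing the primitives and pulling back, we obtain a 1-form $\zeta$ on $M$ with $\|\zeta\|_{C^0}=O(k^{-1/2})$ in a fixed metric. The form $\alpha'=\alpha-\zeta$ has differential $\sum_m B_m$. This differential is supported over the small discs and annihilates $R$.

Consider the Hamiltonian structures $\omega^u=\omega+u\,k^{-1}d\gamma$ for $0\le u\le1$. Let $R^u$ be their Reeb fields for the framing $\alpha$. These have $g_k$-length $O(\ell)$, and hence length $O(1)$ in a fixed metric. So
$$\alpha'(R^u)=1+O(k^{-1/2})>0 .$$
Near the support of $d\alpha'$ we have $\omega^u=\omega$, so $\iota_{R^u}d\alpha'=0$ everywhere. Thus $\alpha'$ stabilizes every $\omega^u$. We obtain stable homotopies
$$(\omega,\alpha)\ \sim\ (\omega,\alpha')\ \sim\ (\Theta/k,\alpha')\ \sim\ (\Theta/k,\lambda),$$
where the first and the last are linear interpolations of stabilizing forms. Doing this at both ends completes the proof. ∎

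## References

[AS] N. Alon, J. Spencer, *The Probabilistic Method*, Wiley.

[BEM] M. S. Borman, Y. Eliashberg, E. Murphy, Existence and classification of overtwisted contact structures in all dimensions, *Acta Math.* 215 (2015).

[BEHWZ] F. Bourgeois, Y. Eliashberg, H. Hofer, K. Wysocki, E. Zehnder, Compactness results in symplectic field theory, *Geom. Topol.* 7 (2003).

[C] R. Cardona, Stability is not open or generic in symplectic four-manifolds, arXiv:2305.13158.

[CEP] R. Cardona, O. Edtmair, R. Prasad, KAM splittings and equidistributed periodic orbits for stable hypersurfaces, arXiv:2609.25465.

[CG] R. Cardona, F. Gironella, Non-density results in high dimensional stable Hamiltonian topology, arXiv:2407.01357.

[CFP] K. Cieliebak, U. Frauenfelder, G. P. Paternain, Stability is not open, arXiv:0908.2540.

[CV1] K. Cieliebak, E. Volkov, First steps in stable Hamiltonian topology, *J. Eur. Math. Soc.* 17 (2015), 321–404. Statements are quoted from arXiv:1003.5084.

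[CV2] K. Cieliebak, E. Volkov, Stable Hamiltonian structures in dimension three are supported by open books, arXiv:1012.3854.

[D] S. K. Donaldson, Symplectic submanifolds and almost-complex geometry, *J. Differential Geom.* 44 (1996).

[G] E. Giroux, Géométrie de contact: de la dimension trois vers les dimensions supérieures, *Proc. ICM 2002*, Vol. II.

[IMP] A. Ibort, D. Martínez Torres, F. Presas, On the construction of contact submanifolds with prescribed topology, *J. Differential Geom.* 56 (2000).

[MT] D. Martínez Torres, The geometry of 2-calibrated manifolds, *Port. Math.* 66 (2009).

[McD] D. McDuff, Applications of convex integration to symplectic and contact geometry, *Ann. Inst. Fourier* 37 (1987).

[R] R. C. Robinson, Generic properties of conservative systems, *Amer. J. Math.* 92 (1970).

[TMZ] M. Farajzadeh Tehrani, M. McLean, A. Zinger, Normal crossings singularities for symplectic topology, *Adv. Math.* 339 (2018).

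[TW] W. Thurston, H. Winkelnkemper, On the existence of contact forms, *Proc. Amer. Math. Soc.* 52 (1975).
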